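\documentclass[a4paper,10pt,leqno]{amsart}
\title{The Farrell-Jones Conjecture for $\GL_n(\IZ)$ without reduction theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb,enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pt}{pt}
\DeclareMathOperator{\tr}{tr}
\newcommand{\GL}{{\mathit{GL}}}
\newcommand{\FS}{\mathit{FS}}
\newcommand{\VCyc}{{\mathcal{VC}\mathrm{yc}}}
\newcommand{\VPol}{{\mathcal{VP}\mathrm{ol}}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calu}{\mathcal{U}}
\newcommand{\calv}{\mathcal{V}}
\newcommand{\calw}{\mathcal{W}}
\newcommand{\bfK}{{\mathbf K}}
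\newcommand{\bfL}{{\mathbf L}}
\newcommand{\e}{{\varepsilon}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem*{gtheorem}{General Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

\begin{document}

\begin{abstract}
We give a short proof that $\GL_n(\IZ)$ satisfies the Farrell-Jones Conjecture in $K$- and $L$-theory with coefficients in additive categories. The argument extends to all discrete subgroups of $\GL_n(\IR)$.
\end{abstract}

\maketitle

\section*{Introduction}

According to the Farrell-Jones Conjecture~\cite{FJ-iso}, the algebraic $K$- and $L$-theory of a group ring can be assembled from those of the virtually cyclic subgroups. The purpose of this paper is a simpler proof of the following result of Bartels, L\"uck, Reich and R\"uping~\cite{BLRR}.

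\begin{mtheorem}
For every $n$ the group $\GL_n(\IZ)$ satisfies the Farrell-Jones Conjecture in $K$-theory and in $L$-theory, in the sense of Definition~\ref{def:FJC}.
\end{mtheorem}

The proof in~\cite{BLRR} builds an equivariant cover of a flow space out of three parts. Long orbits are covered using~\cite{BLR-covers}, short periodic orbits using~\cite{BL-flow}, and a neighborhood of infinity using Grayson's reduction theory. The third part has parabolic isotropy groups. This leads to an induction over $n$, which in $L$-theory has to be carried out for wreath products. Kasprowski-R\"uping~\cite{KR} later simplified the first two parts. Their theorem gives no uniform thickness of the cover if the action is not cocompact, so the third part and the induction remain; see the survey~\cite{Bartels-ICM}.

We replace all three parts by one elementary construction. The resulting isotropy groups are virtually polycyclic. Hence no reduction theory, no induction over $n$ and no wreath products are needed.

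\subsection*{The statement of the conjecture}

A \emph{family} of subgroups of $G$ is a non-empty set of subgroups that is stable under conjugation and passage to subgroups. We write $E_\calf G$ for the classifying space of a family $\calf$. The families of virtually cyclic and of virtually polycyclic subgroups are denoted by $\VCyc$ and $\VPol$.

\begin{definition}[FJC] \label{def:FJC}
A group $G$ satisfies the \emph{$K$-theoretic Farrell-Jones Conjecture relative to $\calf$} if the assembly map
\[
H_j^G(E_\calf G;\bfK_\cala) \to H_j^G(\pt;\bfK_\cala) = K_j\bigl({\textstyle\int_G \cala}\bigr)
\]
is an isomorphism for every additive $G$-category $\cala$ and every $j \in \IZ$. The \emph{$L$-theoretic} conjecture asks the same of
\[
H_j^G\bigl(E_\calf G;\bfL^{\langle -\infty\rangle}_\cala\bigr) \to H_j^G\bigl(\pt;\bfL^{\langle -\infty\rangle}_\cala\bigr) = L^{\langle -\infty\rangle}_j\bigl({\textstyle\int_G \cala}\bigr)
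\]
for every additive $G$-category $\cala$ with involution. We write \emph{FJC} for the two conjectures together, and omit the family when it is $\VCyc$.
\end{definition}

\subsection*{Extension to discrete linear groups}

Integrality enters the proof in only one proposition. There it can be traded for the Margulis Lemma and the Tits alternative, with the following outcome.

\begin{gtheorem}
Suppose that a subgroup of finite index in $G$ is isomorphic to a discrete subgroup of some $\GL_n(\IR)$. Then $G$ satisfies the FJC, and so does $G \wr F$ for every finite group $F$.
\end{gtheorem}

In this generality the statement appears to be new. Farrell-Jones~\cite{FJ-GL} treat torsion free discrete subgroups with coefficients in $\IZ$, in $L$-theory and lower $K$-theory. Building on~\cite{BLRR}, the FJC was proved for subgroups of $\GL_n(\IQ)$ by R\"uping~\cite{Rueping} and for lattices in virtually connected Lie groups by Kammeyer-L\"uck-R\"uping~\cite{KLR}.

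\begin{example}[Rings that are finite over $\IZ$]
If the additive group of a ring $R$ is finitely generated, then $R^n \cong \IZ^k \oplus T$ with $T$ finite. So $\GL_n(R)$ embeds in $\aut(\IZ^k \oplus T)$, which contains $\GL_k(\IZ)$ with finite index. The General Theorem therefore applies to all groups commensurable to a subgroup of $\GL_n(R)$. This recovers the General Theorem of~\cite{BLRR}.
\end{example}

\subsection*{Outline of the proof}

We quote three results about assembly maps, all of which are also inputs to~\cite{BLRR}. The first is the criterion of Bartels-L\"uck and Wegner, stated as Theorem~\ref{thm:criterion} below. The other two are as follows.

\begin{theorem}[{\cite[Theorems~1.11 and~0.1]{BFL}}] \label{thm:inputs} \
\begin{enumerate}[(i)]
\item \emph{(Transitivity principle)} If $G$ satisfies the FJC relative to $\calf$ and every member of $\calf$ satisfies the FJC, then $G$ satisfies the FJC.
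\item Virtually polycyclic groups satisfy the FJC.
\end{enumerate}
\end{theorem}

Apart from these, the proof of the Main Theorem uses only textbook facts about non-positive curvature and linear groups.

Section~\ref{sec:flow} introduces the flow space $\FS$, a disk bundle over the space of inner products. In Section~\ref{sec:covers} we cover the quotient $\GL_n(\IZ)\backslash \FS$ by long thin sets of uniform thickness. No group action is involved in this step, and neither periodic orbits nor infinity need separate treatment. General position comes from a volume count: a Lipschitz image of a $D$-dimensional set cannot fill a cube of dimension $D+1$.

In Section~\ref{sec:isotropy} we lift this cover to $\FS$ and bound its isotropy groups. Elements that move a point almost along its flow line have commutators that almost fix the point. These commutators have bounded integral trace. This is a polynomial identity, and it forces virtual solvability. Section~\ref{sec:transfer} deduces the Main Theorem, and Section~\ref{sec:general} the General Theorem.

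Several ideas are borrowed. Long thin covers originate in the work of Farrell-Jones and in~\cite{BLR-covers}. Bounding their dimension by stretching $D+1$ collections of disjoint sets along the flow is the scheme of~\cite{KR}, where it is credited to Bartels and Sauer. Long covers of the quotient of a flow space also occur in~\cite{BL-td}, and long thin covers for non-free actions in~\cite{HW}. The use of virtually solvable local groups in place of a description of infinity goes back to the collapsing arguments behind~\cite{FJ-GL}. Lemma~\ref{lem:identities} is a form of the escape from subvarieties of Eskin-Mozes-Oh~\cite{EMO}. Section~\ref{sec:transfer} is a Riemannian version of the arguments in~\cite{BL-flow,Wegner}, which descend from the focal transfer of~\cite{FJ-rigid}. What is new is the uniform covering Theorem~\ref{thm:covers} with its proof, and its combination with Proposition~\ref{prop:isotropy}.

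%====================================================================

\section{The space of inner products and its geodesic flow} \label{sec:flow}

In a metric space, $B_\rho(A)$ denotes the open $\rho$-neighborhood of a point or subset $A$, and $\dist(A,A')$ the infimum of the distances between points of $A$ and $A'$. A cover has \emph{dimension at most $N$} if each point lies in at most $N+1$ of its members.

Let $X$ be the manifold of positive definite symmetric real $(n,n)$-matrices, with the identity matrix $o$ as base point. The group $\GL_n(\IR)$ acts transitively by $g \cdot x = gxg^{T}$ and preserves the Riemannian metric $\langle A,B\rangle_x = \tr(x^{-1}Ax^{-1}B)$. With this metric $X$ is complete, simply connected and non-positively curved~\cite[Chapter~II.10]{BH}. Hence each $\exp_x \colon T_xX \to X$ is a diffeomorphism, and its inverse $\log_x$ is $1$-Lipschitz~\cite[Chapter~I, \S 13]{Helgason}.

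Give $TX$ the Sasaki metric, in which a path $v(t) \in T_{x(t)}X$ has squared speed $|x'(t)|^2 + |\frac{\nabla}{dt}v(t)|^2$. Put
\[
\FS := \{ v \in TX \mid |v| \le 2\}, \qquad D := \dim \FS = n(n+1),
\]
and let $d$ be the path metric of this manifold with boundary. Its balls are connected, the foot point map $\FS \to X$ is $1$-Lipschitz, and $d(v,w) \le |v-w|$ if $v$ and $w$ have the same foot point. The group $\GL_n(\IR)$ acts isometrically and cocompactly on $\FS$. This action commutes with the geodesic flow $\Phi$, given by $\Phi_t(v) = c'(t)$ for $v \in T_xX$ and $c(t) = \exp_x(tv)$.

\begin{definition}[Tame flow] \label{def:tame}
A continuous flow $\Phi$ on a metric space is \emph{$D$-tame} if for every $T > 0$ there is a constant $C = C(T) \ge 1$ such that:
\begin{enumerate}[(a)]
\item for $|t| \le T$ the map $\Phi_t$ is $C$-Lipschitz and moves each point by at most $C$;
\item for $0 < \delta \le 1$ each ball of radius $T$ can be covered by at most $C\delta^{-D}$ balls of radius $\delta$.
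\end{enumerate}
\end{definition}

A discrete subgroup $\Gamma \subseteq \GL_n(\IR)$ acts properly on $\FS$, so $\Gamma\backslash \FS$ is a metric space with $d(\Gamma v,\Gamma w) = \inf_{\gamma \in \Gamma} d(\gamma v,w)$.

\begin{lemma} \label{lem:tame}
The flow on $\FS$ and the induced flow on $\Gamma\backslash \FS$ are $D$-tame.
\end{lemma}

\begin{proof}
Both $d(v,\Phi_tv)$ and the norm of the differential of $\Phi_t$ at $v$ are continuous $\GL_n(\IR)$-invariant functions of $(t,v)$. They are therefore bounded on $[-T,T] \times \FS$, which gives~(a). Every ball of radius $T$ has a translate inside the compact set of those $v \in \FS$ whose foot point is within distance $T$ of $o$. This set is covered by finitely many Lipschitz images of $[0,1]^D$, which gives~(b). Property~(a) passes to the quotient by the formula for the metric, and~(b) because the projection maps open balls onto open balls of the same radius.
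\end{proof}

The next lemma adds up errors along the flow.

\begin{lemma} \label{lem:chain}
Let $v_0,\dots,v_\ell \in \FS$ and $t_1,\dots,t_\ell \in \IR$ with $\sum_j |t_j| \le T$. Suppose that for each $j$ we have $d(\Phi_{t_j}v_{j-1},v_j) \le \delta$ or $d(v_{j-1},\Phi_{-t_j}v_j) \le \delta$. Then
\[
d\bigl(v_0,\Phi_{-(t_1+\dots+t_\ell)}v_\ell\bigr) \le \ell\, C(T)\, \delta.
\]
\end{lemma}

\begin{proof}
By Definition~\ref{def:tame}~(a), consecutive points of the sequence $\Phi_{-(t_1+\dots+t_j)}v_j$, $j = 0,\dots,\ell$, have distance at most $C(T)\delta$.
\end{proof}

%====================================================================

\section{Long thin covers of uniform thickness} \label{sec:covers}

\begin{theorem} \label{thm:covers}
Let $\Phi$ be a $D$-tame flow on a metric space $Q$, and let $\alpha,\eta > 0$. Then there are $\delta > 0$ and an open cover $\calw$ of $Q$ such that:
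\begin{enumerate}[(i)]
\item the dimension of $\calw$ is at most $4D+3$;
\item each member of $\calw$ is contained in $\Phi_{[-2\alpha,2\alpha]}(B_\eta(q))$ for some $q \in Q$;
\item for each $q \in Q$ the set $\Phi_{[-\alpha,\alpha]}(B_\delta(q))$ is contained in a member of $\calw$.
\end{enumerate}
\end{theorem}

For the rest of this section put $C := C(\alpha+\eta)$ and $A^\alpha := \Phi_{[-\alpha,\alpha]}(A)$ for $A \subseteq Q$. Call a collection $\cala$ of non-empty subsets of $Q$ \emph{sparse} if there is $\sigma > 0$ with
\[
\diam A \le \eta - \sigma \quad \text{and} \quad \dist(A^\alpha,A') \ge \sigma
\]
for all $A \in \cala$ and all $A' \in \cala \setminus \{A\}$. Since $\dist(A^\alpha,A') \le C \cdot \dist((A')^\alpha,A)$, it is enough to check the second condition for each pair in one of its two orders. If $\cala$ is sparse, then so is its \emph{$\rho$-thickening} $\{B_\rho(A) \mid A \in \cala\}$ for small $\rho > 0$: the diameters grow by at most $2\rho$, and the distances drop by at most $(C+1)\rho$. We say that $\cala$ \emph{reaches} the point $q$ if $q \in A^\alpha$ for some $A \in \cala$.

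\begin{lemma} \label{lem:step}
Let $\cala_0,\dots,\cala_D$ be sparse collections. Let $\calv$ be a collection of balls of radius $\eta/4$ with $\dist(V^\alpha,(V')^\alpha) \ge 1$ for all distinct $V,V' \in \calv$. Then there are sparse collections $\cala_0^+,\dots,\cala_D^+$ that together reach all points reached by $\cala_0,\dots,\cala_D$ and all points of the balls in $\calv$.
\end{lemma}

\begin{proof}
Choose $\rho > 0$ such that the $\rho$-thickening of each $\cala_i$ is sparse. Define $f = (f_0,\dots,f_D) \colon Q \to [0,\rho]^{D+1}$ by
\[
f_i(q) := \min\Bigl\{\rho,\ \inf_{A \in \cala_i} \dist(\{q\}^\alpha,A)\Bigr\},
\]
where $\inf \emptyset = \infty$. Each $f_i$ is $C$-Lipschitz.

Let $0 < \e \le 1$ and $V \in \calv$. As $V$ is covered by at most $C\e^{-D}$ balls of radius $\e$, the $\e$-neighborhood of $f(V)$ in the maximum norm is covered by as many cubes of side length $(2C+2)\e$. So its volume is at most $C(2C+2)^{D+1}\e$. Fix $\e$, independently of $V$, such that this number is less than $\rho^{D+1}$. For each $V$ we can then choose a point $(r_0(V),\dots,r_D(V)) \in (0,\rho)^{D+1}$ outside this neighborhood. In other words,
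\begin{equation} \label{eq:generic}
\text{for every $q \in V$ there is $i$ with } |f_i(q) - r_i(V)| \ge \e.
\end{equation}
Let $\cala_i^+$ consist of the enlarged sets
\[
A^+ := A \cup \bigcup_{V \in \calv} \bigl(B_{r_i(V)}(A) \cap V^\alpha\bigr), \qquad A \in \cala_i,
\]
together with the non-empty ones among the new sets
\[
V_i := \{q \in V \mid f_i(q) \ge r_i(V) + \e\}, \qquad V \in \calv.
\]

Points that were reached before are still reached. Let $q \in V \in \calv$, and take $i$ as in~\eqref{eq:generic}. Either $q \in V_i$, or $f_i(q) < r_i(V) < \rho$. In the second case there are $A \in \cala_i$ and $|t| \le \alpha$ with $\Phi_tq \in B_{r_i(V)}(A) \cap V^\alpha \subseteq A^+$. In both cases $\cala_i^+$ reaches $q$.

It remains to see that $\cala_i^+$ is sparse. The enlarged sets form a sparse collection because $A^+ \subseteq B_\rho(A)$. The new sets do so by the assumption on $\calv$. Finally we claim that $\dist(V_i^\alpha,A^+) \ge \e$. A point of $V_i^\alpha$ has distance at least $r_i(V)+\e$ from $A$, hence at least $\e$ from $B_{r_i(V)}(A)$. The rest of $A^+$ lies in the sets $(V')^\alpha$ with $V' \ne V$, and these have distance at least $1 \ge \e$ from $V^\alpha$.
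\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:covers}]
Choose a maximal subset of $Q$ whose points have pairwise distance at least $\eta/4$. The balls of radius $\eta/4$ around these points cover $Q$. Call two distinct such balls $V,V'$ adjacent if $\dist(V^\alpha,(V')^\alpha) < 1$. The centers of adjacent balls have distance less than $1+2C+\eta$. By Definition~\ref{def:tame}~(b), the number of balls adjacent to a given one is therefore uniformly bounded. So we can color the balls with finitely many colors such that adjacent balls have different colors.

Start with $D+1$ empty collections and apply Lemma~\ref{lem:step} once for each color. We obtain sparse collections $\cala_0,\dots,\cala_D$ that together reach every point of $Q$. Choose $\rho > 0$ such that their $\rho$-thickenings are sparse, and put
\[
\calw := \bigl\{\Phi_{[-2\alpha,2\alpha]}(B_\rho(A)) \bigm| A \in \cala_0 \cup \dots \cup \cala_D\bigr\}, \qquad \delta := \rho/C.
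\]
The members of $\calw$ are open, and~(ii) holds since $\diam B_\rho(A) < \eta$.

If $\Phi_tq \in B_\rho(A)$ and $\Phi_{t'}q \in B_\rho(A')$ for distinct $A,A' \in \cala_i$, then $|t-t'| > \alpha$ by sparseness. The interval $[-2\alpha,2\alpha]$ has room for at most four numbers with pairwise distance greater than $\alpha$. Hence $q$ lies in at most $4(D+1)$ members of $\calw$, which is~(i).

Given $q \in Q$, choose $i$, $A \in \cala_i$ and $|t| \le \alpha$ with $\Phi_tq \in A$. Then $\Phi_t(B_\delta(q)) \subseteq B_\rho(A)$, and so $\Phi_{[-\alpha,\alpha]}(B_\delta(q)) \subseteq \Phi_{[-2\alpha,2\alpha]}(B_\rho(A))$. This proves~(iii), and in particular that $\calw$ covers $Q$.
\end{proof}

%====================================================================

\section{Isotropy groups of long thin sets} \label{sec:isotropy}

Let $\Gamma$ be a subgroup of $\GL_n(\IR)$. For $v \in \FS$ and $\alpha,\eta > 0$ put
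\begin{equation} \label{eq:Lambda}
P := \Phi_{[-2\alpha,2\alpha]}(B_\eta(v)), \qquad
\Sigma := \{\gamma \in \Gamma \mid \gamma P \cap P \ne \emptyset\}, \qquad
\Lambda := \langle \Sigma \rangle.
\end{equation}
The set $\Sigma$ is symmetric and contains the unit $e$. We write $\Sigma^k$ for the set of products of $k$ elements of $\Sigma$, and $[a,b] = aba^{-1}b^{-1}$ for group elements $a,b$.

\begin{proposition} \label{prop:isotropy}
Let $\Gamma = \GL_n(\IZ)$. For every $\alpha > 0$ there is $\eta > 0$ such that for all $v \in \FS$ the group $\Lambda$ of~\eqref{eq:Lambda} is virtually polycyclic.
\end{proposition}

The proof uses two lemmas. The first gives information about short words in $\Sigma$, and the second shows that short words suffice.

\begin{lemma} \label{lem:commutators}
For all $\alpha,\e > 0$ and $\ell \in \IN$ there is $\eta > 0$ such that the following holds for all $\Gamma$ and $v$. If $g$ is given by a word of length at most $\ell$ in letters $s^{\pm 1}$, $s \in \Sigma$, in which each $s$ has exponent sum zero, then $d(v,gv) < \e$.
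\end{lemma}

\begin{proof}
Put $C := C(4\alpha\ell)$. For each $s \in \Sigma$ choose $u,u' \in B_\eta(v)$ and $t(s) \in [-4\alpha,4\alpha]$ with $su = \Phi_{t(s)}u'$. Then also $s^{-1}u' = \Phi_{-t(s)}u$, and hence
\[
d(\Phi_{\pm t(s)}v,\, s^{\pm 1}v) \le (C+1)\eta.
\]
Let $g_j$ be the product of the first $j$ letters of the word, and put $t_j := \pm t(s)$ if the $j$-th letter is $s^{\pm 1}$. Applying $g_{j-1}$ to the inequality gives $d(\Phi_{t_j}g_{j-1}v,g_jv) \le (C+1)\eta$. The $t_j$ add up to zero, so Lemma~\ref{lem:chain} yields $d(v,gv) \le \ell C(C+1)\eta$. This is less than $\e$ for small $\eta$.
\end{proof}

\begin{lemma} \label{lem:identities}
Let $p(a_1,\dots,a_r)$ be a polynomial in the entries of the matrices $a_i \in \GL_n(\IC)$ and of their inverses. There is $k \in \IN$ such that the following holds for every symmetric subset $\Sigma \subseteq \GL_n(\IC)$ containing $e$. If $p$ vanishes whenever all $a_i$ lie in $\Sigma^k$, then it vanishes whenever all $a_i$ lie in the Zariski closure of $\langle \Sigma \rangle$.
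\end{lemma}

\begin{proof}
Let $E$ be the vector space of those functions of $g \in \GL_n(\IC)$ that are polynomials of degree at most $\deg p$ in the entries of $g$ and $g^{-1}$. It is finite dimensional and invariant under left translations. Put $k := \dim E$ and $E_j := \{f \in E \mid f|_{\Sigma^j} = 0\}$. Then $E_0 \supseteq E_1 \supseteq \cdots$, and
\[
E_{j+1} = \{f \in E \mid (g \mapsto f(sg)) \in E_j \text{ for all } s \in \Sigma\}.
\]
So the sequence is constant as soon as two consecutive terms agree. We have $E_j = E_{j+1}$ for some $j \le k$. Thus every $f \in E_k$ vanishes on $\langle \Sigma \rangle$, and hence on its Zariski closure. Now apply this to the variables of $p$ one after the other.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:isotropy}]
The operator norm satisfies $\|g\|^2 = \|gg^T\|$, and $gg^T = g \cdot o$. Hence there is $\e > 0$ such that $d_X(o,g \cdot o) < \e$ implies $\|g\| < 1+1/n$, and so $|\tr g| < n+1$. Since the action on $X$ is transitive and the trace is invariant under conjugation, the same bound on the trace holds if $g$ moves any point of $X$, or of $\FS$, by less than $\e$. Put
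\[
\theta(a_1,a_2,a_3,a_4) := \tr\bigl([a_1,a_2][a_3,a_4]\bigr), \qquad p := \prod_{j=-n}^{n} (\theta - j).
\]
Choose $k$ for $p$ by Lemma~\ref{lem:identities}. Then choose $\eta$ for $\alpha$, $\e$ and $\ell = 8k$ by Lemma~\ref{lem:commutators}.

For $a_1,\dots,a_4 \in \Sigma^k$ the element $[a_1,a_2][a_3,a_4]$ moves $v$ by less than $\e$. Its trace is an integer of absolute value less than $n+1$, so $p(a_1,\dots,a_4) = 0$. Consequently $p$ vanishes for all arguments in the Zariski closure $H \subseteq \GL_n(\IC)$ of $\Lambda$.

The identity component $H^0$ is a connected Lie group of finite index in $H$. For arguments in $H^0$ the continuous function $\theta$ takes finitely many values, so it is constant. Let $A_1,\dots,A_4$ lie in the Lie algebra $\mathfrak h$ of $H^0$. Differentiating $\theta(e^{t_1A_1},\dots,e^{t_4A_4})$ at $0$, once in each variable, gives
\[
\tr\bigl((A_1A_2-A_2A_1)(A_3A_4-A_4A_3)\bigr) = 0.
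\]
Thus $\tr(AB) = 0$ for all $A,B \in [\mathfrak h,\mathfrak h]$. By Cartan's criterion~\cite[Section~4.3]{Humphreys}, a Lie algebra of complex matrices with this property is solvable. Hence $\mathfrak h$ and $H^0$ are solvable. Finally, solvable subgroups of $\GL_n(\IZ)$ are polycyclic by a theorem of Mal'cev~\cite[Chapter~2]{Segal}. This applies to $\Lambda \cap H^0$, which has finite index in $\Lambda$.
\end{proof}

An \emph{open $\calf$-cover} of a $G$-space is a $G$-invariant open cover $\calu$ such that each $U \in \calu$ has its stabilizer in $\calf$ and is disjoint from all its translates $gU \ne U$.

\begin{corollary} \label{cor:cover}
Let $\Gamma = \GL_n(\IZ)$. For every $\alpha > 0$ there are $\delta > 0$ and an open $\VPol$-cover $\calu$ of $\FS$ of dimension at most $4D+3$ such that each set $\Phi_{[-\alpha,\alpha]}(B_\delta(v))$, $v \in \FS$, is contained in a member of $\calu$.
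\end{corollary}

\begin{proof}
Take $\eta$ from Proposition~\ref{prop:isotropy}. By Lemma~\ref{lem:tame} we can apply Theorem~\ref{thm:covers} to $\Gamma\backslash \FS$ and obtain $\delta$ and $\calw$. Let $\pi \colon \FS \to \Gamma\backslash \FS$ be the projection. Define $\calu$ to consist of the connected components of the sets $\pi^{-1}(W)$, $W \in \calw$. This is a $\Gamma$-invariant open cover of dimension at most $4D+3$, and two translates of a member are equal or disjoint. Each set $\Phi_{[-\alpha,\alpha]}(B_\delta(v))$ is connected and lies in some $\pi^{-1}(W)$, so it lies in a member of $\calu$.

Let $U$ be a component of $\pi^{-1}(W)$. By Theorem~\ref{thm:covers}~(ii) we have $\pi^{-1}(W) \subseteq \Gamma P$ for some $P$ as in~\eqref{eq:Lambda}. By the definition of $\Lambda$, the set $\Gamma P$ is the disjoint union of the open sets $\gamma\Lambda P$, $\gamma\Lambda \in \Gamma/\Lambda$. The connected set $U$ lies in one of them, say $\gamma\Lambda P$. Its stabilizer is then contained in $\gamma\Lambda\gamma^{-1} \in \VPol$.
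\end{proof}

%====================================================================

\section{Strong transfer reducibility over \texorpdfstring{$\VPol$}{VPol}} \label{sec:transfer}

We recall the notions of~\cite[Sections~2 and~3]{Wegner}. A \emph{strong homotopy action} of $G$ on a space $Z$ is a continuous map
\[
\Psi \colon \coprod_{j \ge 0} (G \times [0,1])^j \times G \times Z \to Z
\]
satisfying
\begin{align*}
\Psi(\dots,g,0,g',\dots) &= \Psi(\dots,g,\Psi(g',\dots)), & \Psi(e,t,g,\dots) &= \Psi(g,\dots),\\
\Psi(\dots,g,1,g',\dots) &= \Psi(\dots,gg',\dots), & \Psi(\dots,t,e,x) &= \Psi(\dots,x),\\
\Psi(\dots,t,e,t',\dots) &= \Psi(\dots,tt',\dots), & \Psi(e,x) &= x.
\end{align*}
Let $S \subseteq G$ be finite and symmetric with $e \in S$, and let $k \in \IN$. For $a \in S$ let $F_a$ be the set of maps $\Psi(g_k,t_k,\dots,t_1,g_0,-) \colon Z \to Z$ with $g_i \in S$ and $g_k \cdots g_0 = a$. A \emph{step} leads from $(g,x) \in G \times Z$ to $(ga^{-1}a',x')$ if $a,a' \in S$ and $f(x) = f'(x')$ for some $f \in F_a$ and $f' \in F_{a'}$. Let $S^m_{\Psi,S,k}(g,x)$ be the set of points obtained from $(g,x)$ by $m$ steps. The group $G$ acts on $G \times Z$ by left multiplication on the first factor.

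\begin{definition}[Strongly transfer reducible; {\cite[Definition~3.1]{Wegner}}] \label{def:str}
The group $G$ is \emph{strongly transfer reducible} over $\calf$ if there is $N$ such that for all $S$, $k$ and $m$ as above there are
\begin{enumerate}[(i)]
\item a compact contractible controlled $N$-dominated metric space $Z$ with a strong homotopy action $\Psi$ of $G$;
\item an open $\calf$-cover of $G \times Z$ of dimension at most $N$ such that each set $S^m_{\Psi,S,k}(g,x)$ lies in one of its members.
\end{enumerate}
\end{definition}

Here \emph{controlled $N$-dominated} means that $\id_Z$ is homotopic, by homotopies with arbitrarily small tracks, to maps that factor through finite $CW$-complexes of dimension at most $N$. Our $Z$ will be a disk of dimension at most $N$, for which this is trivially true.

\begin{theorem}[Bartels-L\"uck, Wegner] \label{thm:criterion}
Let $\calf$ be a family of subgroups of $G$ that is closed under overgroups of finite index. If $G$ is strongly transfer reducible over $\calf$, then $G$ satisfies the FJC relative to $\calf$.
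\end{theorem}

The $K$-theoretic part is~\cite[Theorem~1.1]{Wegner}. The $L$-theoretic part is~\cite[Theorem~1.1~(ii)]{BL-Borel}, whose hypothesis of transfer reducibility follows from the case $k = 1$, $m = |S|$ of Definition~\ref{def:str}.

\begin{theorem} \label{thm:str}
The group $\Gamma = \GL_n(\IZ)$ is strongly transfer reducible over $\VPol$, with $N = 4D+3$.
\end{theorem}

\begin{proof}
Let $S$, $k$ and $m$ be given. Choose $b > 0$ with $(k+1)\,d_X(o,so) \le b$ for all $s \in S$, and put
\[
\ell := 4m(k+1), \qquad \alpha := \ell b.
\]
Take $\delta$ and $\calu$ for this $\alpha$ from Corollary~\ref{cor:cover}. Then choose $R \ge b$ with $\alpha\, C(\alpha)/R < \delta$. Let $Z \subseteq Z' \subseteq X$ be the closed balls around $o$ of radius $R$ and $R+b$. The space $Z$ is a disk of dimension $D/2$.

For $t \in [0,1]$ let $h_t \colon X \to X$ fix $Z$ and move a point at distance $R+u \ge R$ from $o$ radially to distance $R+tu$. Then $h_1 = \id$, $h_0(X) = Z$ and $h_th_{t'} = h_{tt'}$. As in~\cite[Section~2]{Wegner}, these identities show that
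\[
\Psi(g_j,t_j,\dots,t_1,g_0,x) := (h_0 \circ g_j \circ h_{t_j} \circ \dots \circ g_1 \circ h_{t_1} \circ g_0)(x)
\]
is a strong homotopy action on $Z$. Define a continuous $\Gamma$-map
\[
\iota \colon \Gamma \times Z' \to \FS, \qquad \iota(g,x) := \tfrac1R \log_{gx}(go).
\]
It takes values in $\FS$ since $R+b \le 2R$.

By a \emph{move} $z \to z'$ between points of $\Gamma \times Z'$ we mean one of
\[
(g,x) \to (gs^{-1},sx) \quad (s \in S), \qquad\qquad (g,x) \to (g,h_tx) \quad (t \in [0,1]).
\]
We claim that for every move there is $\tau \in [0,b]$ with
\begin{equation} \label{eq:move}
d\bigl(\Phi_\tau \iota(z),\iota(z')\bigr) \le b/R.
\end{equation}
By equivariance we may assume $g = e$. Put $v := \iota(z) = \frac1R\log_x(o)$. For a move of the first kind, $\iota(z') = \frac1R\log_x(s^{-1}o)$. Since $\log_x$ is $1$-Lipschitz, \eqref{eq:move} holds with $\tau = 0$. For a move of the second kind we may assume $x \notin Z$, so $|v| \ge 1$. The geodesic $c(\tau) = \exp_x(\tau v)$ arrives at $o$ at time $R$. It passes through $h_tx$ at a time $\tau \ge 0$ with $\tau \le \tau|v| = d_X(x,h_tx) \le b$. Therefore
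\[
\iota(z') = \tfrac1R (R-\tau)\, c'(\tau) = (1-\tau/R)\,\Phi_\tau v.
\]
This vector has distance at most $\tau|v|/R \le b/R$ from $\Phi_\tau v$, which proves the claim.

Let $(g,x) \in \Gamma \times Z$ and $f \in F_a$. The formula for $\Psi$ leads from $(g,x)$ to $(ga^{-1},f(x))$ in $2(k+1)$ moves. These stay in $\Gamma \times Z'$, because each $g_i \in S$ increases the distance from $o$ by at most $b/(k+1)$, while $h_t$ does not increase it. If a step leads from $(g,x)$ to $(g',x')$, then $(ga^{-1},f(x)) = (g'(a')^{-1},f'(x'))$. So every point of $S^m_{\Psi,S,k}(g,x)$ is joined to $(g,x)$ by $\ell$ moves, each traversed forwards or backwards. By~\eqref{eq:move}, Lemma~\ref{lem:chain} and the inequality $\ell\, C(\alpha)\, b/R < \delta$, we get
\[
\iota\bigl(S^m_{\Psi,S,k}(g,x)\bigr) \subseteq \Phi_{[-\alpha,\alpha]}\bigl(B_\delta(\iota(g,x))\bigr).
\]
The right hand side lies in a member of $\calu$. Hence the non-empty sets among the $\iota^{-1}(U) \cap (\Gamma \times Z)$, $U \in \calu$, form an open $\VPol$-cover as required in Definition~\ref{def:str}.
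\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Theorems~\ref{thm:str} and~\ref{thm:criterion}, the group $\GL_n(\IZ)$ satisfies the FJC relative to $\VPol$. Now apply Theorem~\ref{thm:inputs}.
\end{proof}

%====================================================================

\section{Proof of the General Theorem} \label{sec:general}

\begin{lemma} \label{lem:discrete}
Proposition~\ref{prop:isotropy} holds for every discrete subgroup $\Gamma \subseteq \GL_n(\IR)$.
\end{lemma}

\begin{proof}
The curvature of $X$ is bounded, and the kernel $\{\pm 1\}$ of the action on $X$ is central. So the Margulis Lemma~\cite[Section~8.3]{BGS} provides $\e > 0$ and $m \in \IN$ with the following property: for each $x \in X$, the group $\Gamma_\e(x)$ generated by all $\gamma \in \Gamma$ with $d_X(x,\gamma x) < \e$ has a nilpotent subgroup of index at most $m$. This subgroup contains all $m!$-th powers in $\Gamma_\e(x)$. By a theorem of Zassenhaus~\cite[Chapter~3]{Wehrfritz}, solvable subgroups of $\GL_n(\IR)$ have derived length at most some $c = c(n)$.

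Define words by $w_0 := [a,b]^{m!}$ and $w_{j+1} := [w_j,w_j']$, where $w_j'$ is a copy of $w_j$ in new variables. Then $w_c$ is a non-trivial element of a free group on variables $a_i,b_i$, $1 \le i \le 2^c$. It evaluates to the identity matrix whenever all $[a_i,b_i]$ lie in one group $\Gamma_\e(x)$. Choose $k$ such that Lemma~\ref{lem:identities} applies to every entry of the matrix $w_c - 1$. Then choose $\eta$ for $\alpha$, $\e$ and $\ell = 4k$ by Lemma~\ref{lem:commutators}.

If $x$ is the foot point of $v$, then $[a,b] \in \Gamma_\e(x)$ for all $a,b \in \Sigma^k$. Hence the law $w_c = 1$ holds for arguments in $\Sigma^k$, and therefore in all of $\Lambda$. In particular, $\Lambda$ has no non-abelian free subgroup. By the Tits alternative~\cite[Theorem~1]{Tits}, such a subgroup of $\GL_n(\IR)$ is virtually solvable. So the identity component $H^0$ of the Zariski closure of $\Lambda$ is a connected solvable Lie group. Discrete subgroups of such groups are polycyclic~\cite[Chapter~III]{Raghunathan}. This applies to $\Lambda \cap H^0$, which has finite index in $\Lambda$.
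\end{proof}

\begin{proof}[Proof of the General Theorem]
The proofs of Corollary~\ref{cor:cover} and Theorem~\ref{thm:str} use only that $\Gamma$ is discrete and that the conclusion of Proposition~\ref{prop:isotropy} holds. By Lemma~\ref{lem:discrete} and Theorems~\ref{thm:criterion} and~\ref{thm:inputs}, all discrete subgroups of all $\GL_n(\IR)$ thus satisfy the FJC.

Let $G_0 \subseteq G$ have finite index and be discrete in $\GL_n(\IR)$, and let $F$ be a finite group, possibly trivial. Then $G_0^F$ has finite index in $G \wr F$ and is a discrete group of block diagonal matrices in $\GL_{n|F|}(\IR)$. Induce this representation to $G \wr F$. The result is faithful and finite dimensional. Its restriction to $G_0^F$ contains the original representation as a direct summand, so the image of $G_0^F$ is discrete. As the index is finite, the image of $G \wr F$ is discrete as well. Hence $G \wr F$ satisfies the FJC.
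\end{proof}

%====================================================================

\end{document}
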